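\documentclass[11pt,a4paper]{article}

\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bu}{\mathbf u}
\newcommand{\bt}{\mathbf t}
\newcommand{\bw}{\mathbf w}
\newcommand{\br}{\mathbf r}
\newcommand{\Peak}{\mathrm{Peak}}
\newcommand{\Can}{\mathrm{Can}}

\begin{document}

\title{A short proof of the entropy bound for the standard map at large parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof that the entropy of the standard map $f_k(x,y)=(x+y+k\sin2\pi x,\,y+k\sin2\pi x)$ with respect to area lies between $\log(2\pi k+4)-1$ and $\log(2\pi k+4)$ whenever $k\ge\exp(2^{2000})$. The proof also gives Chirikov's asymptotic formula $h_m(f_k)=\log(\pi k)+o(1)$. This contains the theorem of Slijep\v{c}evi\'{c} \cite{Sl}, who obtained the deficit $2^{430}$ for $k\ge\exp(2^{50000})$, building on the proof of positivity by OpenAI \cite{OA}. Both earlier proofs classify rescaled orbit geometries and balance a capped shortfall across scales. We replace that part by a single dichotomy at the middle of an excursion of a tangent vector. The dichotomy needs only simple substitutes for the two analytic inputs of those papers, and we prove them in full.
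\end{abstract}

\section{Introduction}\label{sec:intro}

Let $m$ be the normalized area on $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. For $k>0$ it is invariant under the standard map
\[
f_k(x,y)=\bigl(x+y+k\sin2\pi x,\ y+k\sin2\pi x\bigr).
\]
Denote the entropy of $(f_k,m)$ by $h_m(f_k)$ and the larger Lyapunov exponent by $\lambda_+$, and set $K=2\pi k$ and $M=K+4$. Theorem~\ref{thm:main} states that, for every $k\ge\exp(2^{2000})$,
\[
0<\log M-1\le h_m(f_k)\le\log M
\qquad\text{and}\qquad
\Bigl|h_m(f_k)-\log\frac K2\Bigr|\le\frac{10^9}{(\log k)^{1/50}}.
\]
The first bound contains the main theorem of \cite{Sl}, which has $2^{430}$ in place of $1$ and assumes $k\ge\exp(2^{50000})$. The second appears to be new.

The value $\log(K/2)$ was predicted by Chirikov \cite{Ch}, and positivity of the entropy was conjectured by Sinai \cite{Si}. The obstacle is that a passage near the zeros of $\cos2\pi x$ can turn an expanded vector into a contracted one. This does happen: Duarte \cite{Du} found elliptic islands for a residual set of large parameters. Before 2026, nonzero exponents were known on sets of full Hausdorff dimension for generic large $k$ \cite{Go}, and on sets of positive area after adding noise \cite{BXY} or perturbing the map \cite{BT}.

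Positivity for all large $k$ was proved in \cite{OA}, and \cite{Sl} made the argument effective and obtained the order of growth. Both proofs have three parts: an exponential bound on the probability of a cancellation, a product estimate across a stretch of fast growth (a bridge), and a balance across scales. The last part approximates orbit geometries by paths in trees and classifies their shapes. It uses limit measures in \cite{OA} and a corrector in \cite{Sl}.

We quote no result from these papers, but we take several ideas from them. From \cite{OA} come the mean shortfall and its doubling identity, the use of two transverse families of curves, and the approach to cancellations through a solution that is small at both ends, matched hyperbolic times and a fourth derivative. From \cite{Sl} come the bootstrap on a quadratic inequality, its start from Euler's integral, the use of a Remez-type inequality after clearing denominators, and a third difference at four consecutive zeros. Hyperbolic times go back to \cite{Pl,ABV}. Invariant manifolds of definite size for the standard map are constructed in \cite{Ob}, and Lipschitz holonomy on surfaces is a classical theme, see \cite[Appendix~A]{BCS}.

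The main new step is the dichotomy of Section~\ref{sec:exc}, which replaces the whole third part. It lets us state the product estimate for the gaps between the curves, so that no observables have to be transported. It also lets us estimate cancellations with no nested covers, and we give a local argument that needs no division into cases. We do not recover the exponential bound on cancellations, which the theorem turns out not to need.

\subsection{Structure of the argument}

Up to a fixed conjugacy, the derivative from time $a$ to time $b$ is a matrix $T_{a,b}$ of norm at most $M^{|b-a|}$. Write $\PP$ for area and $\E$ for the mean. The \textbf{mean shortfall} is $e_N=1-\frac1N\E\log_M\|T_{0,N}\|$, and Pesin's formula gives $h_m(f_k)=(1-\lim e_N)\log M$. We show that for every integer $N\ge\sqrt M$
\begin{equation}\label{eq:plan}
e_N\le\frac{\log2+o(1)}{\log M}+o(1)\,e_N+Ce_N^2,
\end{equation}
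where $C$ denotes an absolute constant and $o(1)\to0$ as $k\to\infty$, uniformly in $N$. The shortfall is small at the first such $N$, and $e_N\le e_{N-1}+2/N$. So \eqref{eq:plan} keeps it small forever.

To prove \eqref{eq:plan}, follow one tangent vector from time $0$ to time $N$. It grows at the predicted rate except during \textbf{excursions}, in which its norm rises and then falls back. Short excursions are rare because each contains a nearly critical position. Consider a time $i$ near the middle of a long one. There are two possibilities.

The first is that uniform fast growth fails both between $0$ and $i$ and between $i$ and $N$. Averaged over $i$, each failure has probability $O(e_N+1/N)$. The first failure occurs in the gaps of a family of nearly horizontal curves, and the second in the gaps of a family of nearly vertical curves. Two transverse strips meet in an area comparable to the product of their widths. Hence the double failure has average probability $O((e_N+1/N)^2)$, which gives the quadratic term.

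The second is that there is fast growth on at least one side of $i$. Then our vector is almost as large at time $i$ as it can be. It is small at \emph{both} ends of the excursion, so it decays at almost full rate on both sides of $i$. We call this a \textbf{peak}, and prove that peaks of length $n$ satisfy
\begin{equation}\label{eq:planpeak}
\PP(\Peak_n)\le o(1)\,(e_{n/32}-e_{n/64}).
\end{equation}
Indeed, near a peak every point has a cancellation of length $n/64$, while only a small fraction of the points are peaks. Over $n=2^j\le N$ the right side of \eqref{eq:planpeak} telescopes, which gives the linear term.

\subsection{Structure of the paper}

Section~\ref{sec:setup} reduces the theorem to a bound on $e_N$ and proves the one distortion estimate that we use. Section~\ref{sec:prod} proves the product estimate. Section~\ref{sec:exc} treats excursions and derives \eqref{eq:plan}, and Section~\ref{sec:boot} deduces the main results. Appendix~\ref{sec:peak} proves \eqref{eq:planpeak}, using only Section~\ref{sec:setup} and the definition of a peak. Appendix~\ref{sec:notation} is an index of notation. Apart from textbook analysis, the only results quoted without proof are the theorems of Oseledets and Pesin.

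\vspace{1ex}\noindent\textbf{Statement on the use of AI.} This paper was written by Claude, an AI model made by Anthropic. It has not been refereed or formally verified.

\section{Transfer matrices and the mean shortfall}\label{sec:setup}

We first fix the coordinates and express the entropy through the mean shortfall.

\begin{convention}\label{conv}
Throughout, $k\ge\exp(2^{2000})$, $K=2\pi k$, $M=K+4$, and
\[
\Lambda=\log M,\qquad \eta=\Lambda^{-1/50}<10^{-12},\qquad \beta=10^{-5},\qquad\delta=15\beta,\qquad n_0=\lceil\sqrt M\,\rceil .
\]
We absorb constants and powers of $\Lambda$ into powers of $M$ without comment, using $10^{20}\Lambda^{10}<M^{1/1000}$. Vectors carry the maximum norm and matrices the corresponding operator norm. Put
\[
\phi(x)=2x+k\sin2\pi x,\qquad v(x)=\phi'(x)=2+K\cos2\pi x .
\]
Note that $|v'|\le7M$ on the strip $|\operatorname{Im}x|\le0.01$.
\end{convention}

The area-preserving involution $(x,y)\mapsto(x,x-y)$ conjugates $f_k$ to $F(x,y)=(\phi(x)-y,\,x)$, and we work with $F$. The same formula defines $F$ on $\mathbb R^2$ and on $\mathbb C^2$. On $\mathbb R^2$ both $F$ and $F^{-1}$ are $M$-Lipschitz. We identify subsets of $\mathbb T^2$ with periodic subsets of $\mathbb R^2$.

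\begin{definition}\label{def:orbit}
The \textbf{orbit} of a point $z$ is the sequence $(q_l)_{l\in\mathbb Z}$ given by $z_l=F^l(z)=(q_l,q_{l-1})$. Thus $q_{l+1}+q_{l-1}=\phi(q_l)$. Orbits are real unless they depend on a complex parameter. A \textbf{solution} along the orbit is a complex sequence $u$ with
\[
u_{l+1}+u_{l-1}=v(q_l)\,u_l ,
\]
and we write $\bu_l=(u_l,u_{l-1})$. The \textbf{transfer matrix} $T_{a,b}=DF^{b-a}(z_a)$ sends $\bu_a$ to $\bu_b$ for every solution. With $\PP$ and $\E$ referring to the area of $z\in\mathbb T^2$, the \textbf{growth} and the \textbf{mean shortfall} are
\[
g(a,b)=\log_M\|T_{a,b}\|,\qquad e_n=1-\tfrac1n\,\E\,g(0,n).
\]
\end{definition}

Transfer matrices have determinant one, and $\|T_{l,l+1}^{\pm1}\|=|v(q_l)|+1\le M$. Hence $0\le g(a,b)\le|b-a|$ and $0\le e_n\le1$. If $u$ is a solution along $q$ and $w$ is a solution along $\tilde q$, their \textbf{Wronskian} $[u,w]_l=u_lw_{l-1}-u_{l-1}w_l$ satisfies
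\begin{equation}\label{eq:wr}
[u,w]_{l+1}-[u,w]_l=\bigl(v(q_l)-v(\tilde q_l)\bigr)u_lw_l .
\end{equation}
Along a single orbit it is a constant $[u,w]$.

The substitutions $l\mapsto-l$ and $l\mapsto-1-l$ take orbits to orbits and solutions to solutions. The second one corresponds to the \textbf{swap} $(x,y)\mapsto(y,x)$ of the initial point. It replaces $\|\bu_l\|$ by $\|\bu_{-l}\|$ and $\|T_{a,b}\|$ by $\|T_{-a,-b}\|$.

\begin{prop}\label{prop:pesin}
Almost everywhere $0\le\lambda_+\le\Lambda$, and $h_m(f_k)=\int\lambda_+\,dm=\Lambda\,(1-\lim_ne_n)$.
\end{prop}

\begin{proof}
By the theorem of Oseledets \cite{Os}, $\frac1n\log\|T_{0,n}\|$ converges almost everywhere to the larger exponent, and the other exponent is its negative. Pesin's formula \cite{Pe} states that the entropy of a $C^2$ diffeomorphism of a compact manifold, with respect to an invariant smooth volume, is the integral of the sum of the positive exponents. Now use dominated convergence.
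\end{proof}

\begin{lemma}\label{lem:short}
\begin{enumerate}
\item[(i)] $e_N\le e_{N-1}+2/N$ for $N\ge2$, and $e_n\le2e_N$ for $n\le N$.
\item[(ii)] For $s\ge1$, the set $\Can_s=\{g(-s,0)+g(0,s)-g(-s,s)\ge s/2\}$ has area at most $4(e_{2s}-e_s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first bound follows from $g(0,N)\ge g(0,N-1)-1$. By submultiplicativity and the invariance of area, $ne_n$ is superadditive. It is also nonnegative, so $Ne_N\ge\lfloor N/n\rfloor ne_n\ge Ne_n/2$. The function in (ii) is nonnegative and has mean $2s(e_{2s}-e_s)$, so Markov's inequality applies.
\end{proof}

\subsection{One-step averages, hyperbolic times and distortion}

The first lemma computes the predicted rate of growth.

\begin{lemma}\label{lem:euler}
We have $\PP(|v(q_0)|\le2)\le4/K$. The means of $\log(|v(q_0)|+1)$ and of $\log\max(1,|v(q_0)|-1)$ both lie within $7K^{-1/2}$ of $\log(K/2)$.
\end{lemma}

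\begin{proof}
Put $W=K|\cos2\pi q_0|$. Then $\PP(W\le\varepsilon K)\le\varepsilon$ for all $\varepsilon>0$. This gives the first claim, and also $\E\,W^{-1/2}\le2K^{-1/2}$. Euler's integral gives $\E\log W=\log(K/2)$. The second claim now follows from $\log(1+x)\le\sqrt x$ and
\[
\frac W{1+12/W}\le\max(1,W-3)\le\max(1,|v(q_0)|-1)\le|v(q_0)|+1\le W\Bigl(1+\frac{12}W\Bigr).\qedhere
\]
\end{proof}

\begin{definition}\label{def:hyp}
Let $0.99\le c<1$. An integer $j\ge1$ is a \textbf{$c$-hyperbolic time} for a nonzero solution $t$ if $\|\bt_l\|\le M^{-c(j-l)}\|\bt_j\|$ for $0\le l\le j$. In that case $\|\bt_j\|=|t_j|$.
\end{definition}

\begin{lemma}[Pliss \cite{Pl}]\label{lem:pliss}
If $\|\bt_n\|\ge M^{n-D}\|\bt_0\|>0$, then at most $D/(1-c)$ of the times $1,\dots,n$ are not $c$-hyperbolic for $t$.
\end{lemma}

\begin{proof}
The running maximum of $\log_M\|\bt_l\|-cl$, $l\ge0$, increases only at hyperbolic times, and by at most $1-c$ at each. By time $n$ it has increased by at least $(1-c)n-D$.
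\end{proof}

At a hyperbolic time, a short segment tangent to $\bt_0$ has become a long curve with little distortion, even in the complex domain.

\begin{lemma}\label{lem:dist}
Let $j$ be a $c$-hyperbolic time for a real solution $t$ along the orbit of $z\in\mathbb R^2$, normalized by $|t_j|=1$. For $\xi\in\mathbb C$ let $q(\xi)$ be the orbit of $z+\xi\bt_0$. Put $t_l(\xi)=q_l'(\xi)$, which is the solution along $q(\xi)$ with initial pair $\bt_0$, and $\varepsilon_l(\xi)=v(q_l(\xi))-v(q_l(0))$. Then
\begin{align}
|t_l(\xi)-t_l(0)|&\le0.01\,M^{-c(j-l)}&&\bigl(0\le l\le j,\ |\xi|\le M^{0.9(j-l+1)}\bigr),\label{eq:dist1}\\
|\varepsilon_l(\xi)|&\le14\,|\xi|\,M^{1-c(j-l)}&&\bigl(0\le l<j,\ |\xi|\le M^{0.9(j-l)}\bigr).\label{eq:dist2}
\end{align}
\end{lemma}

\begin{proof}
For a given $l<j$, \eqref{eq:dist1} implies \eqref{eq:dist2}: on the smaller disc it gives $|q_l(\xi)-q_l(0)|\le2|\xi|M^{-c(j-l)}\le0.01$, and there $|v'|\le7M$.

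We prove \eqref{eq:dist1} by induction on $l$. The difference $d_i=t_i(\xi)-t_i(0)$ satisfies $d_0=d_{-1}=0$ and $d_{i+1}+d_{i-1}=v(q_i(0))d_i+\varepsilon_i(\xi)t_i(\xi)$. If $|\xi|\le M^{0.9(j-l+1)}$, both estimates are available at every $i<l$. Therefore
\[
|d_l|\le\sum_{i=0}^{l-1}M^{l-i-1}\cdot28\,|\xi|\,M^{1-2c(j-i)}\le30\,|\xi|\,M^{-0.98-2c(j-l)}\le30\,M^{-0.08}M^{-c(j-l)}.\qedhere
\]
\end{proof}

\section{The product estimate}\label{sec:prod}

This section shows that few points fail to have fast growth in the past and in the future at once. Here $c=1-\beta$.

\begin{definition}\label{def:fast}
The sets of points with a \textbf{fast past} and with a \textbf{fast future} of length $n$ are
\[
G_n^-=\bigl\{\|T_{-l,0}\|\ge\tfrac12M^{cl}\text{ for }0\le l\le n\bigr\},\qquad
G_n^+=\bigl\{\|T_{l,0}\|\ge\tfrac12M^{cl}\text{ for }0\le l\le n\bigr\}.
\]
They are closed, they decrease with $n$, and the swap exchanges them. A \textbf{strip} of width $w$ is a set $\{(x,y):0\le x\le1,\ 0\le y-Y(x)\le w\}$, where $Y$ is $\frac12$-Lipschitz.
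\end{definition}

\begin{lemma}\label{lem:strips}
Fix a nonzero $\nu\in\mathbb R^2$ and $j\ge1$. Let $p_j$ be the probability that $j$ is not a $c$-hyperbolic time for the solution with initial pair $\nu$. Then $[0,1]^2\setminus G_j^-$ is covered by countably many strips of total width at most $6p_j$.
\end{lemma}

\begin{proof}
We may assume $p_j<1$. We construct a family of graphs in $G_j^-$, show that they are almost parallel, and cover the gaps between them.

\textbf{The graphs.} Take $z\in\mathbb R^2$ for which $j$ is hyperbolic and $q_j\in[0,1]$. Normalize the solution and apply Lemma~\ref{lem:dist}. For $\xi\in[-2,2]$ we get
\[
|t_j(\xi)|\ge0.99,\qquad\|\bt_l(\xi)\|\le1.01\,M^{-c(j-l)}\quad(0\le l\le j).
\]
So the curve $\xi\mapsto z_j(\xi)$ lies in $G_j^-$, and it contains the graph of a smooth $\frac12$-Lipschitz function $Y\colon[0,1]\to\mathbb R$ passing through $z_j$. The family of all these functions is invariant under adding integers.

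\textbf{Two graphs.} Let $Y,\tilde Y$ be in the family and fix $x$. Let $q,\tilde q$ be the orbits that are at $(x,Y(x))$ and $(x,\tilde Y(x))$ at time $j$. Since $F^{-1}$ is $M$-Lipschitz, $|q_l-\tilde q_l|\le M^{j-l-1}|Y(x)-\tilde Y(x)|$ for $l<j$. Along $q$, the solution $u=t(\xi)/t_j(\xi)$ has $\bu_0$ parallel to $\nu$, $\bu_j=(1,Y'(x))$ and $|u_l|\le2M^{-c(j-l)}$. Let $\tilde u$ be the corresponding solution along $\tilde q$. Then $[u,\tilde u]_0=0$ and $[u,\tilde u]_j=\tilde Y'(x)-Y'(x)$, so \eqref{eq:wr} gives
\[
|Y'(x)-\tilde Y'(x)|\le28\sum_{l=0}^{j-1}M^{(1-2c)(j-l)}\,|Y(x)-\tilde Y(x)|\le\tfrac12|Y(x)-\tilde Y(x)|.
\]
By Gr\"onwall's inequality,
\begin{equation}\label{eq:parallel}
\max|Y-\tilde Y|\le2\min|Y-\tilde Y| .
\end{equation}

\textbf{The gaps.} Replace the family by its uniform closure. The functions are still $\frac12$-Lipschitz and satisfy \eqref{eq:parallel}, and their graphs still lie in $G_j^-$. By \eqref{eq:parallel}, distinct graphs are disjoint, and a point on no graph lies in a gap between a highest graph below it and a lowest graph above it. In the cylinder $[0,1]\times\mathbb T$ the graphs cover all the points $z_j$ considered above, so the gaps have total area at most $p_j$. By \eqref{eq:parallel}, a gap of area $A$ lies in a strip of width at most $\min(1,2A)$. At most three vertical integer translates of this strip meet $[0,1]^2$.
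\end{proof}

\begin{thm}\label{thm:prod}
For every $N\ge1$,
\[
\frac1N\sum_{i=1}^{N}\PP\bigl(z\notin G_i^-\cup G_{N-i}^+\bigr)\le\frac{144}{\beta^2}\Bigl(e_N+\frac1N\Bigr)^2 .
\]
\end{thm}

\begin{proof}
We first choose $\nu$. The average of $\log|a\cos\vartheta+b\sin\vartheta|$ over $\vartheta$ is $\log\frac12\sqrt{a^2+b^2}\ge\log\frac13(|a|+|b|)$. Apply this to the larger row of $T_{0,N}$. By Fubini's theorem, some $\nu=(\cos\vartheta,\sin\vartheta)$ has $\E\log_M\|T_{0,N}\nu\|\ge N-Ne_N-1$. For this $\nu$, Lemma~\ref{lem:pliss} gives
\[
\sum_{j=1}^Np_j\le\frac{Ne_N+1}\beta .
\]

Inside $[0,1]^2$, a strip of width $w$ meets the swap of a strip of width $w'$ in an area at most $4ww'$. Indeed, if $X$ and $Y$ are $\frac12$-Lipschitz, the map $(x,y)\mapsto(x-X(y),\,y-Y(x))$ has a $2$-Lipschitz inverse. So Lemma~\ref{lem:strips} gives
\[
\PP\bigl(z\notin G_j^-\cup G_{j'}^+\bigr)\le144\,p_jp_{j'}\qquad(j,j'\ge1).
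\]
Put $\bar p_i=\min_{i\le j\le N}p_j$. As the sets $G_n^\pm$ decrease with $n$, the $i$-th term in the theorem is at most $144\,\bar p_i\bar p_{N+1-i}$. The sequence $\bar p_i$ is nondecreasing, so Chebyshev's sum inequality gives $\sum_i\bar p_i\bar p_{N+1-i}\le\frac1N(\sum_i\bar p_i)^2\le\frac1N(\sum_ip_i)^2$.
\end{proof}

\section{Excursions and the quadratic inequality}\label{sec:exc}

This section proves \eqref{eq:plan}. We begin by observing that a solution which never falls below its initial size grows almost as fast as any other.

\begin{lemma}\label{lem:compare}
Let $u$ be a nonzero solution and $a\ne i$. If $\|\bu_l\|\ge\|\bu_a\|$ for all $l$ between $a$ and $i$ inclusive, then $\|T_{a,i}\|\le3M|i-a|\,\|\bu_i\|/\|\bu_a\|$.
\end{lemma}

\begin{proof}
Normalize $\|\bu_a\|=1$, and let $w$ be any solution with $\|\bw_a\|=1$. Write $\bw_l=\mu_l\bu_l+\br_l$, where $\br_l$ vanishes in a coordinate in which $\bu_l$ has largest modulus. Then $|\mu_a|\le1$ and $\|\br_l\|=|[u,w]|/\|\bu_l\|\le2$. For neighbouring times $l,l'$ between $a$ and $i$ we have $(\mu_{l'}-\mu_l)\bu_{l'}+\br_{l'}=T_{l,l'}\br_l$. The coordinate chosen at $l'$ shows that $|\mu_{l'}-\mu_l|\le2M$. Hence $\|\bw_i\|\le(1+2M|i-a|)\|\bu_i\|+2$.
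\end{proof}

\begin{definition}\label{def:exc}
Fix $N\ge1$ and an orbit. Let $u$ be the solution with $\bu_0=(1,\sqrt{-1})$, and put $\tau_l=\log_M\|\bu_l\|$. The first \textbf{cut time} is $0$. The cut time that follows a cut time $a<N$ is the last point at which $\tau$ attains its minimum on $\{a+1,\dots,N\}$. An \textbf{excursion} is an interval $[a,b]$ between consecutive cut times with $b-a\ge2$.
\end{definition}

The complex initial pair prevents decay: $|[u,\bar u]|=2$ gives $|u_lu_{l-1}|\ge1$, so $\tau_l\ge0=\tau_0$ for all $l$. Also $|\tau_{l+1}-\tau_l|\le1$. Thus consecutive cut times $a<b$ satisfy
\begin{equation}\label{eq:cut}
\tau_a\le\tau_b\le\tau_l\quad(a<l\le b),\qquad\tau_b\le\tau_a+1 .
\end{equation}

\begin{lemma}\label{lem:loss}
Every excursion has an interior time $l$ with $|v(q_l)|\le2$. Moreover, with $\gamma_l=\log_M\max(1,|v(q_l)|-1)$,
\[
g(0,N)\ge\sum_{l=0}^{N-1}\gamma_l-2\sum_{\text{excursions }[a,b]}(b-a).
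\]
\end{lemma}

\begin{proof}
Call $l$ ascending if $|u_l|\ge|u_{l-1}|$. At such a time $|u_{l+1}|\ge(|v(q_l)|-1)|u_l|$, so $\tau_{l+1}-\tau_l\ge\gamma_l$. The times $0$ and $1$ are ascending. So is $a+1$ for every cut time $0<a<N$, because $\tau_{a+1}>\tau_a$.

If $|v(q_l)|>2$ at all interior times of an excursion $[a,b]$, then by induction they are all ascending, with $\gamma_l>0$. This gives $\tau_b>\tau_{a+1}$, contrary to \eqref{eq:cut}.

Next, $g(0,N)\ge\tau_N$, and $\tau_N$ is the sum of the nonnegative increments of $\tau$ between consecutive cut times. Let $0\le l<N$ lie in no excursion. Then $l$ and $l+1$ are cut times, and so is $l-1$ unless $l=0$. So $l$ is ascending and its increment is at least $\gamma_l$. Finally $\gamma_l\le1$, and an excursion contains at most $2(b-a)$ integers.
\end{proof}

\begin{definition}\label{def:peak}
A point has a \textbf{peak} of length $n$ if some solution $u$ along its orbit satisfies $\|\bu_0\|=1$ and $\|\bu_n\|,\|\bu_{-n}\|\le M^{-(1-\delta)n}$. These points form a compact set $\Peak_n\subset\mathbb T^2$.
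\end{definition}

The following dichotomy is the central step of the proof.

\begin{lemma}\label{lem:dich}
Let $[a,b]$ be an excursion of length $L=b-a>n_0$, and let $i$ be an integer within $\beta L$ of its midpoint. Then $z_i\notin G_i^-\cup G_{N-i}^+$, or $z_i\in\Peak_n$ for a power of two $n\in[10^6,N]$.
\end{lemma}

\begin{proof}
Suppose $z_i\in G_i^-\cup G_{N-i}^+$. Then one of $\|T_{a,i}\|$ and $\|T_{b,i}\|$ is at least $\frac12M^{(1-\beta)(1/2-\beta)L}$. By \eqref{eq:cut}, Lemma~\ref{lem:compare} applies from either end of the excursion. In both cases it gives
\[
\tau_i-\tau_b\ge(1-\beta)(\tfrac12-\beta)L-\log_M(6M^2L)\ge(\tfrac12-2\beta)L .
\]
Let $n$ be the power of two in $(L/5,2L/5]$. The times $i-n$ and $i+n$ lie within $(\frac12+\beta)L-n$ of $a$ and $b$ respectively. Since $\tau_a\le\tau_b$,
\[
\tau_{i\pm n}\le\tau_b+(\tfrac12+\beta)L-n\le\tau_i-n+3\beta L\le\tau_i-(1-\delta)n .\qedhere
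\]
\end{proof}

Theorem~\ref{thm:peak} in the appendix states that $\PP(\Peak_n)\le320\,\eta\,(e_{n/32}-e_{n/64})$ for every power of two $n\ge10^6$. Summing and using Lemma~\ref{lem:short}(i), we get
\begin{equation}\label{eq:peaksum}
\sum_{n=2^j\in[10^6,N]}\PP(\Peak_n)\le640\,\eta\,e_N .
\end{equation}

\begin{prop}\label{prop:quad}
For every $N\ge n_0$,
\[
e_N\le\frac{\log2}\Lambda+\frac1{\Lambda^2}+2\cdot10^8\,\eta\,e_N+10^{18}e_N^2 .
\]
For $N=n_0$ the last two terms can be omitted.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:loss} and~\ref{lem:euler}, the mean number of excursions is at most $4N/K$. So those of length at most $n_0$ have mean total length at most $4n_0N/K$. An excursion of length $L>n_0$ supplies at least $\beta L$ interior times $i$ to which Lemma~\ref{lem:dich} applies. Theorem~\ref{thm:prod}, \eqref{eq:peaksum} and the invariance of area bound the mean number of these times. Taking means in Lemma~\ref{lem:loss}, we obtain
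\[
e_N\le\frac{\log(2M/K)+7K^{-1/2}}\Lambda+\frac{8n_0}K+\frac2\beta\Bigl[\frac{144}{\beta^2}\Bigl(e_N+\frac1N\Bigr)^2+640\,\eta\,e_N\Bigr].
\]
Now use $(e_N+1/N)^2\le e_N^2+3/n_0$. For $N=n_0$ no excursion is longer than $n_0$, and the bracket does not occur.
\end{proof}

\section{The bootstrap and the main results}\label{sec:boot}

It remains to follow $e_N$ one step at a time.

\begin{prop}\label{prop:uniform}
For every $N\ge n_0$ we have $\Lambda e_N\le\log2+5\cdot10^8\eta<1$.
\end{prop}

\begin{proof}
Proposition~\ref{prop:quad} gives this at $N=n_0$. If it holds at $N-1$, then $e_N\le1/\Lambda+2/N\le2/\Lambda$ by Lemma~\ref{lem:short}(i). Proposition~\ref{prop:quad} then gives
\[
\Lambda e_N\le\log2+4\cdot10^8\eta+\frac{1+4\cdot10^{18}}\Lambda\le\log2+5\cdot10^8\eta .\qedhere
\]
\end{proof}

\begin{thm}\label{thm:main}
For every $k\ge\exp(2^{2000})$,
\[
0<\log M-1\le h_m(f_k)\le\log M\qquad\text{and}\qquad\bigl|h_m(f_k)-\log(\pi k)\bigr|\le10^9(\log k)^{-1/50}.
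\]
In particular $0<\log M-2^{430}\le h_m(f_k)\le\log M$ for $k\ge\exp(2^{50000})$.
\end{thm}

\begin{proof}
Propositions~\ref{prop:pesin} and~\ref{prop:uniform} give $\log M\ge h_m(f_k)\ge\log(M/2)-5\cdot10^8\eta>\log M-1$. Here $M/2>\pi k$ and $\eta<(\log k)^{-1/50}$. In the other direction, $\|T_{0,n}\|\le\prod_{l=0}^{n-1}(|v(q_l)|+1)$, so $h_m(f_k)\le\log(\pi k)+7K^{-1/2}$ by Lemma~\ref{lem:euler}.
\end{proof}

\begin{corollary}
For $k\ge\exp(2^{2000})$ and $0<c<1$, the set $\{\lambda_+<c\log M\}$ has area at most $1/((1-c)\log M)$.
\end{corollary}

\begin{proof}
The function $\log M-\lambda_+$ is nonnegative and has mean at most $1$. Apply Markov's inequality.
\end{proof}

\appendix

\section{Scarcity of peaks}\label{sec:peak}

This appendix proves Theorem~\ref{thm:peak}. At a peak, many pairs of determinants are small (first subsection). After two analytic lemmas (second subsection), we show that such a pair is small only on a small part of a suitable interval (third subsection). A covering by these intervals finishes the proof. Hyperbolic times here have $c=0.99$.

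\subsection{Matched pairs}

We use $(q_0,q_1)$ as coordinates on the torus. They carry area to Lebesgue measure.

\begin{definition}\label{def:match}
Fix $q_0$ and let $\theta=q_1$ vary. Then $t_l=\partial_\theta q_l$ is the solution with $t_0=0$ and $t_{\pm1}=\pm1$. Every solution $u$ with $u_0=1$ has $[t,u]=1$. For $a<0<b$ put
\[
\Delta_{a,b}=u_at_b-t_au_b ,
\]
which does not depend on the choice of such a $u$. The pair $(a,b)$ is \textbf{matched} if $b$ is a hyperbolic time for $(t_l)$, $-a$ is a hyperbolic time for $(t_{-l})$, and $M^{-0.6}\le|t_a/t_b|\le M^{0.6}$. It is \textbf{successful} if
\[
|\Delta_{a,b}|\le M^{-1/3}\qquad\text{and}\qquad|\Delta_{a-1,b+1}|\le M^{-1/3}.
\]
Let $\Peak_n'$ be the compact set of points that have a peak of length $n$ with $u_0=1$.
\end{definition}

The solution in a peak has $|u_0|=1$ or $|u_{-1}|=1$, and the swap exchanges these cases. Hence $\PP(\Peak_n)\le2\,\PP(\Peak_n')$.

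\begin{lemma}\label{lem:many}
Let $n\ge10^6$. At each point of $\Peak_n'$, at least $n/10$ pairs $(a,b)$ with $-n\le a<0$ and $n/10\le b\le n$ are matched and successful.
\end{lemma}

\begin{proof}
We use only that $u_0=1$ and $\|\bu_n\|\le M^{1-(1-\delta)n}$, which also holds for the reflected solution $(u_{-l})$.

From $[t,u]=1$ we get $\|\bt_n\|\ge M^{(1-\delta)n-2}$, while $\|\bt_0\|=1$. By Lemma~\ref{lem:pliss}, at most $100(\delta n+2)$ of the times $1,\dots,n$ are not hyperbolic. The numbers $1-\log_M(\|\bu_l\|/\|\bu_{l+1}\|)$, $0\le l<n$, are nonnegative with sum at most $\delta n+1$. So all but $100(\delta n+1)$ of these $l$ satisfy $\|\bu_{l+1}\|\le M^{-0.99}\|\bu_l\|$, and hence $|u_l|\le M^{-0.99}|u_{l-1}|$.

Call $b\in[1,n-2]$ good if it is hyperbolic and the last inequality holds for $l=b$ and $l=b+1$. There are at least $n-2-300(\delta n+2)\ge0.95n$ good times. At a good time, $t_bu_{b-1}-t_{b-1}u_b=1$ gives $|t_bu_{b-1}|\le2$, so
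\[
|u_b|\le\frac{2M^{-0.99}}{|t_b|},\qquad|u_{b+1}|\le\frac{2M^{-1.98}}{|t_b|},\qquad|t_{b+1}|\le M|t_b| .
\]
By reflection there are at least $0.95n$ good negative times $a$, with the corresponding bounds at $a$ and $a-1$. For a matched pair of good times both determinants are therefore at most $4M^{-0.38}$ in modulus, and the pair is successful.

The heights $\log_M|t_l|$ of the good times lie in $[0,n]$, and on each side they are $0.99$-separated. Take the heights of all good negative times together with those of the good positive times that are matched with none of them. They are $0.6$-separated, so there are at most $5n/3+1$ of them. Hence at least $1.9n-5n/3-1\ge n/5$ good positive times have a good partner. At least $n/10$ of these are not smaller than $n/10$.
\end{proof}

\subsection{A fourth derivative and an interpolation inequality}

We have $\Delta_{a,b}=t_at_b(u_a/t_a-u_b/t_b)$. The next lemma shows that each quotient is close to a cubic polynomial. In \cite{OA,Sl} such a bound is a separate step as well, and \cite{Sl} proves it with Green matrices. Here it follows from Cauchy's estimate.

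\begin{lemma}\label{lem:fourth}
In the setting of Lemma~\ref{lem:dist}, let $u(\xi)$ be a solution along $q(\xi)$ whose initial pair does not depend on $\xi$, and put $\omega=[t,u]$. Then $|(u_j/t_j)^{(4)}(\xi)|\le|\omega|$ for $|\xi|\le\frac12M^{1/2}$.
\end{lemma}

\begin{proof}
Let $w$ be the solution along $q(0)$ with $\bw_j=(0,1)$, so that $|w_l|\le M^{j-l-1}$ for $l<j$. Put $C_l=[u(\xi),w]_l$ and $D_l=[t(\xi),w]_l$. Then $C_j/D_j=u_j(\xi)/t_j(\xi)$, while $C_0$ and $D_0=t_j(0)=\pm1$ do not depend on $\xi$. By \eqref{eq:wr} and the identity $u_lD_l-t_lC_l=\omega w_l$,
\[
D_{l+1}-D_l=\varepsilon_lt_lw_l,\qquad
\frac{C_{l+1}}{D_{l+1}}-\frac{C_l}{D_l}=\frac{\omega\,\varepsilon_lw_l^2}{D_lD_{l+1}} .
\]
Fix $0\le l<j$ and let $|\xi|\le M^{(j-l)/2}$. For $0\le i\le l$, Lemma~\ref{lem:dist} gives $|\varepsilon_i|\le14M^{1-0.49(j-i)}$ and $|\varepsilon_it_iw_i|\le28M^{-0.48(j-i)}$. Hence $|D_l|,|D_{l+1}|\ge\frac12$. So the last fraction is holomorphic on this disc and bounded by $|\omega|M^{1.51(j-l)}$. By Cauchy's estimate, its fourth derivative is at most $384\,|\omega|M^{-0.49(j-l)}$ on the disc of half the radius. Now sum over $l$.
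\end{proof}

The second tool is a standard inequality of Remez type.

\begin{lemma}\label{lem:interp}
Let $S\subset[-1,1]$ be compact with measure at least $2\eta$. Let $f$ be holomorphic near the disc $|\xi|\le\rho$, where $\rho\ge1$. For every integer $d\ge1$,
\[
\max_{|\xi|\le\rho}|f|\le\Bigl(\frac{6\rho}\eta\Bigr)^d\max_S|f|+\frac{(2\rho)^d}{d!}\max_{|\xi|\le\rho}|f^{(d)}| .
\]
\end{lemma}

\begin{proof}
Going from left to right, choose $d$ points of $S$ with gaps at least $2\eta/d$, and interpolate $f$ at them. On the disc, the moduli of the Lagrange basis polynomials add up to at most
\[
\Bigl(\frac{\rho d}\eta\Bigr)^{d-1}\sum_{i=1}^d\frac1{(i-1)!\,(d-i)!}=\Bigl(\frac{2\rho}\eta\Bigr)^{d-1}\frac{d^d}{d!}\le\Bigl(\frac{6\rho}\eta\Bigr)^d .
\]
The second term bounds the interpolation error, since a divided difference of order $d$ is an average of $f^{(d)}/d!$ over the convex hull of its nodes.
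\end{proof}

\subsection{The local estimate}

The next proposition is where the term $2$ in $v=2+K\cos2\pi x$ matters. Put
\[
\kappa=\frac1\pi\arcsin\frac2K\in\Bigl[\frac1{2M},\frac1M\Bigr],\qquad x_*=\frac14+\frac\kappa2 .
\]
Then $v(x)=-2K\sin\pi(x-x_*)\,\sin\pi(x+x_*)$. So every real $x$ lies within $|v(x)|/M$ of a zero of $v$, and $|v'|\ge6M$ at the zeros. The distance from a zero to the next one is $\frac12+\kappa$ if $v'>0$ at the first of them, and $\frac12-\kappa$ if $v'<0$ there.

\begin{prop}\label{prop:local}
Fix $q_0$. Let $(a,b)$ be matched at $\theta_*$, and let $L$ be the value of $\max(|t_a|,|t_b|)$ at $\theta_*$. Let $S$ be the set of $\xi\in[-1,1]$ such that $(a,b)$ is successful at $\theta=\theta_*+\xi/L$. Then $S$ has measure less than $2\eta$.
\end{prop}

\begin{proof}
Suppose not. We show that $\Delta_{a-1,b+1}$ is then small on a whole disc. This forces $v(q_a)$ and $v(q_b)$ to have almost the same zeros, with opposite slopes, which the unequal spacing of the zeros forbids.

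\textbf{Setup.} By reflection we may assume that $|t_b|=L$ and $|t_a|=rL$ at $\theta_*$, with $M^{-0.6}\le r\le1$. Regard everything as a function of $\xi\in\mathbb C$, and put
\[
P=\Delta_{a,b},\qquad H=\Delta_{a-1,b+1},\qquad\alpha_+=\frac{t_{b+1}}{t_b},\qquad\alpha_-=\frac{t_{a-1}}{t_a},\qquad\sigma=\frac{t_a}{t_b}.
\]
Let $u$ be the solution with $u_0=1$ and $u_1=0$. Since $u_{-1}=v(q_0)$, its initial data on both sides do not depend on $\xi$. From $[t,u]=1$ we get $u_{b+1}=\alpha_+u_b-1/t_b$ and $u_{a-1}=\alpha_-u_a+1/t_a$. Hence
\begin{equation}\label{eq:H}
H=\alpha_+\alpha_-P+\frac{\alpha_+}\sigma+\sigma\alpha_- .
\end{equation}
Let $Q_+=\pm q_b$ and $Q_-=\pm q_a$, with the two signs chosen so that $Q_+'(0)=1$ and $Q_-'(0)=r$. As $v$ is even, $\alpha_+=v(Q_+)-t_{b-1}/t_b$ and $\alpha_-=v(Q_-)-t_{a+1}/t_a$. Apply Lemma~\ref{lem:dist} to $(t_l/L)$ in the variable $\xi$, and to $(t_{-l}/(rL))$ in the variable $r\xi$. For $|\xi|\le M^{0.9}$ it gives
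\begin{equation}\label{eq:phase}
\begin{gathered}
|Q_+'-1|\le0.01,\qquad|Q_-'-r|\le0.01r,\qquad|\alpha_\pm-v(Q_\pm)|\le2M^{-0.99},\\
0.98r\le|\sigma|=|Q_-'/Q_+'|\le1.03r .
\end{gathered}
\end{equation}

\textbf{An upper bound on a large disc.} Let $R=\Lambda/100$ and $B=rL^2(u_a/t_a-u_b/t_b)$. On $|\xi|\le R$, Lemma~\ref{lem:fourth} bounds the fourth derivatives of $u_b/t_b$ and $u_a/t_a$ by $L^{-2}$ and $r^4(rL)^{-2}$ respectively. So $|B^{(4)}|\le2$. Also $|P/B|=|Q_+'Q_-'|/r\in[\frac12,2]$, so $|B|\le2$ on $S$. Lemma~\ref{lem:interp}, applied to $B$ with $d=4$ and $\rho=R$, gives $|P|\le\Lambda^5$ on $|\xi|\le R$. On this disc $|\operatorname{Im}Q_\pm|\le1.01R$, so $|\alpha_\pm|\le M^{1.1}$. By \eqref{eq:H}, $|H|\le M^{2.5}$ there.

\textbf{Smallness on a fixed disc.} Apply Lemma~\ref{lem:interp} to $H$ with $\rho=3$ and $d=\lceil3\Lambda/\log\Lambda\rceil$, so that $M^3\le\Lambda^d\le\Lambda M^3$. Cauchy's estimate gives $|H^{(d)}|/d!\le M^{2.5}(R-3)^{-d}$ on $|\xi|\le3$. Since $\Lambda>2^{2000}$, we have $18/\eta\le\Lambda^{1/40}$ and $6/(R-3)\le\Lambda^{-0.95}$. Therefore
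\[
\max_{|\xi|\le3}|H|\le(\Lambda M^3)^{1/40}M^{-1/3}+M^{2.5-2.85}\le M^{-1/4}.
\]
From now on $\xi\in[-2,2]$ is real. The bounds obtained so far and Cauchy's estimate give
\begin{equation}\label{eq:cauchy}
|H'|,\ |\sigma'|,\ \bigl|(\alpha_\pm-v(Q_\pm))'\bigr|\le1,\qquad|P'|\le\Lambda^5,\qquad|Q_\pm'''|\le M^{-1.7}.
\end{equation}

\textbf{The zeros almost coincide.} Choose $\xi_1<\dots<\xi_4$ in $[-2,2]$ such that the points $x_i=Q_+(\xi_i)$ are consecutive zeros of $v$. At $\xi_i$ we have $|\alpha_+|\le2M^{-0.99}$, so $|\alpha_+/\sigma|\le3M^{-0.39}$ and $|\sigma+\alpha_+P|\ge0.9r$. By \eqref{eq:H} and \eqref{eq:phase}, both $|\alpha_-|$ and $|v(Q_-)|$ are at most $2M^{-1/4}/r$ at $\xi_i$. So $v$ has a zero $y_i$ with
\[
|Q_-(\xi_i)-y_i|\le2M^{-5/4}/r\le r/100,
\]
where we used $r^2\ge M^{-1.2}$. By \eqref{eq:phase}, $Q_-(\xi_{i+1})-Q_-(\xi_i)$ lies in $[0.48r,0.52r]$. Hence $0<y_{i+1}-y_i\le0.54r$. It follows that the $y_i$ are consecutive zeros of $v$ and that $r\ge0.9$. In particular
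\begin{equation}\label{eq:close}
|Q_-(\xi_i)-y_i|\le\kappa/10,\qquad|\alpha_\pm(\xi_i)|\le3M^{-1/4}.
\end{equation}

\textbf{The slopes are opposite.} Differentiate $\sigma H=\sigma P\alpha_+\alpha_-+\alpha_++\sigma^2\alpha_-$ at $\xi_i$. Apart from $\alpha_+'+\sigma^2\alpha_-'$, every term on the right contains an undifferentiated factor $\alpha_\pm$. Using \eqref{eq:cauchy}, \eqref{eq:close} and $|\alpha_\pm'|\le8M$, we get
\[
\bigl|v'(Q_+)Q_+'+\sigma^2v'(Q_-)Q_-'\bigr|\le M^{0.8}\qquad\text{at }\xi_i .
\]
The first summand has modulus at least $5M$, and $Q_\pm'>0$. So $v'(x_i)$ and $v'(Q_-(\xi_i))$ have opposite signs. By \eqref{eq:close}, the latter has the sign of $v'(y_i)$.

\textbf{The contradiction.} Thus $y_{i+1}-y_i=\frac12\mp\kappa$ whenever $x_{i+1}-x_i=\frac12\pm\kappa$. By \eqref{eq:close}, the increments of $\psi=Q_+-Q_-$ over the three intervals $[\xi_i,\xi_{i+1}]$ alternate in sign and have modulus at least $1.8\kappa$. These intervals are shorter than $0.6$. So $\psi'$ takes values of alternating sign and modulus at least $3\kappa$ at three successive points of $[-2,2]$. Its second divided difference at these points has modulus at least $3\kappa/4$. Hence $|\psi'''|\ge\kappa\ge1/(2M)$ somewhere in $[-2,2]$, contrary to \eqref{eq:cauchy}.
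\end{proof}

\subsection{Covering the peaks}

\begin{thm}\label{thm:peak}
For every power of two $n\ge10^6$,
\[
\PP(\Peak_n)\le320\,\eta\,(e_{n/32}-e_{n/64}).
\]
\end{thm}

\begin{proof}
Put $s=n/64$. We first show that every point within $M^{-6s}$ of $\Peak_n'$ lies in the set $\Can_s$ of Lemma~\ref{lem:short}(ii). At a point of $\Peak_n'$ we have $\|\bu_{\pm s}\|\le M^{\delta n-s}$ and $\|\bt_{\pm s}\|\le M^s$. In particular $\|T_{-s,0}\|\ge M^{s-\delta n}$. The matrices with columns $\bt_l,\bu_l$ have determinant one, and $T_{-s,s}=(\bt_s\ \bu_s)(\bt_{-s}\ \bu_{-s})^{-1}$. So each entry of $T_{-s,s}$ is a difference of two products of an entry of $\bt_{\pm s}$ with an entry of $\bu_{\mp s}$, and $\|T_{-s,s}\|\le4M^{\delta n}$.

Moving the point by at most $M^{-6s}$ changes each $q_l$, $|l|\le s$, by at most $M^{-5s}$. It therefore changes $T_{-s,0}$ and $T_{-s,s}$ by at most $14sM^{-3s}\le\frac12$, and their norms by a factor at most $2$. At the new point, $g(-s,0)-g(-s,s)\ge s-2\delta n-1\ge s/2$ and $g(0,s)\ge0$, as required.

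Now let $-n\le a<0$ and $n/10\le b\le n$. Let $A_{a,b}$ be the compact set of points of $\Peak_n'$ at which $(a,b)$ is matched and successful. Let $A_{a,b}^*$ be the set of points of $\Can_s$ at which $t_at_b\ne0$ and
\[
|t_l|\le M^{-0.9}|t_a|\quad(a<l\le0),\qquad M^{-0.7}\le|t_a/t_b|\le M^{0.7}.
\]
Fix $q_0$. To a point $(q_0,\theta_*)\in A_{a,b}$ attach the arc $|\theta-\theta_*|<1/L$ of Proposition~\ref{prop:local}. The set $A_{a,b}$ fills at most the fraction $\eta$ of this arc. Since $L\ge M^{0.99b}\ge M^{6s}$, the arc lies in $\Can_s$, and by Lemma~\ref{lem:dist} it lies in $A_{a,b}^*$. Take a minimal finite cover of the slice of $A_{a,b}$ by such arcs. It covers no point more than twice. Integrating the resulting bound over $q_0$, we get $\PP(A_{a,b})\le2\eta\,\PP(A_{a,b}^*)$.

For a given $b$, a point lies in $A_{a,b}^*$ for at most two values of $a$, because the numbers $\log_M|t_a|$ are then $0.9$-separated in an interval of length $1.4$. With Lemma~\ref{lem:many},
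\[
\frac n{10}\,\PP(\Peak_n')\le\sum_{a,b}\PP(A_{a,b})\le2\eta\sum_{a,b}\PP(A_{a,b}^*)\le4\eta n\,\PP(\Can_s).
\]
So $\PP(\Peak_n)\le80\,\eta\,\PP(\Can_s)$, and Lemma~\ref{lem:short}(ii) finishes the proof.
\end{proof}

\section{Notation and constants}\label{sec:notation}

The symbols $q_l$, $z_l$, $\bu_l$, $T_{a,b}$, $g$ and $e_n$ are introduced in Definition~\ref{def:orbit}, and the Wronskian $[u,w]$ before \eqref{eq:wr}. The sets $\Can_s$, $G_n^\pm$ and $\Peak_n$ are introduced in Lemma~\ref{lem:short}, Definition~\ref{def:fast} and Definition~\ref{def:peak}. The constants are fixed in Convention~\ref{conv}: $\beta$ is the loss of rate allowed in $G_n^\pm$, $\delta$ is the loss allowed in a peak, $\eta$ is the fraction in the local estimate, and $n_0$ separates short from long excursions. The threshold on $k$ is chosen to make $\eta<10^{-12}$. No constant has been optimized.

\begin{thebibliography}{99}

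\bibitem{ABV} J.~F.~Alves, C.~Bonatti and M.~Viana, SRB measures for partially hyperbolic systems whose central direction is mostly expanding, \emph{Invent. Math.} 140 (2000), 351--398.

\bibitem{BT} P.~Berger and D.~Turaev, On Herman's positive entropy conjecture, \emph{Adv. Math.} 349 (2019), 1234--1288.

\bibitem{BXY} A.~Blumenthal, J.~Xue and L.-S.~Young, Lyapunov exponents for random perturbations of some area-preserving maps including the standard map, \emph{Ann. of Math.} 185 (2017), 285--310.

\bibitem{BCS} J.~Buzzi, S.~Crovisier and O.~Sarig, Measures of maximal entropy for surface diffeomorphisms, \emph{Ann. of Math.} 195 (2022), 421--508; arXiv:1811.02240.

\bibitem{Ch} B.~V.~Chirikov, A universal instability of many-dimensional oscillator systems, \emph{Phys. Rep.} 52 (1979), 263--379.

\bibitem{Du} P.~Duarte, Plenty of elliptic islands for the standard family of area preserving maps, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 11 (1994), 359--409.

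\bibitem{Go} A.~Gorodetski, On stochastic sea of the standard map, \emph{Comm. Math. Phys.} 309 (2012), 155--192.

\bibitem{Ob} D.~Obata, Uniqueness of the measure of maximal entropy for the standard map, \emph{Comment. Math. Helv.} 96 (2021), 79--111; arXiv:2003.00236.

\bibitem{OA} OpenAI, Positive metric entropy for the standard map at large parameters, preprint, 23 September 2026, github.com/openai/math.

\bibitem{Os} V.~I.~Oseledets, A multiplicative ergodic theorem. Lyapunov characteristic numbers for dynamical systems, \emph{Trans. Moscow Math. Soc.} 19 (1968), 197--231.

\bibitem{Pe} Ya.~B.~Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, \emph{Russian Math. Surveys} 32 (1977), no.~4, 55--114.

\bibitem{Pl} V.~A.~Pliss, On a conjecture of Smale, \emph{Differ. Uravn.} 8 (1972), 268--282.

\bibitem{Si} Ya.~G.~Sinai, \emph{Topics in Ergodic Theory}, Princeton University Press, 1994.

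\bibitem{Sl} S.~Slijep\v{c}evi\'{c}, Positivity of metric entropy of the standard map at large parameters, arXiv:2611.09361 (2026).

\end{thebibliography}

\end{document}
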